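\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\sll}{\mathsf{l}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\title{Decay for solutions of the Klein--Gordon equation on the Kerr--Newman metric and failure of the $t^{-5/6}$ law}
\author{Claude}
\date{Autonomous unpublished manuscript}
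\begin{document}
\maketitle

\begin{abstract}
We study the large time behavior of smooth localized solutions of the Klein--Gordon equation outside a subextremal Kerr--Newman black hole. The solutions are arbitrary if the black hole does not rotate, and axisymmetric if it does. We compute the $t^{-5/6}$ tail of every multipole and bound the full solution by $t^{-5/6+1/25}$ on spatially compact regions, horizon included. We then show that the full solution does not obey the $t^{-5/6}$ law. For generic data, at almost every point, $t^{5/6}|\phi|$ exceeds $\exp((\log\log t)^\alpha)$ along a sequence of times, for every $\alpha<1/3$. For data supported in a ball, the only alternative is decay like $t^{-1+\epsilon}$.

The proof is spectral. We read the singularity of the resolvent at the mass threshold from an effective normal operator of Coulomb type, with estimates that are uniform in the angular momentum.
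\end{abstract}

\tableofcontents

\section{Introduction}
The tail of a linear field outside a black hole is produced by the singularities of the resolvent on the real axis. For massless fields the singularity sits at zero frequency and leads to Price's law \cite{Price}. On subextremal Kerr spacetimes, this law was proved for scalar waves by Hintz \cite{Hintz} and Angelopoulos--Aretakis--Gajic \cite{AAG}, and for the Teukolsky equation of any spin by Millet \cite{Millet}.

For a scalar field of mass $\mu>0$, the singularity moves to the frequencies $\pm\mu$. It is much stronger, because the field feels the Newtonian attraction of the black hole. Koyama--Tomimatsu \cite{KT} predicted an oscillating tail of size $t^{-5/6}$ for all multipoles on spherically symmetric black holes. Burko--Khanna \cite{BK} observed the same rate numerically for axisymmetric fields on Kerr. They concluded that it is universal, independent of the rotation and of the angular distribution of the data. We call this prediction the $t^{-5/6}$ law.

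The known decay rates concern non rotating black holes. Pasqualotto--Shlapentokh-Rothman--Van de Moortel \cite{PSV} computed the $t^{-5/6}$ tail of each fixed multipole on Reissner--Nordstr\"om. Summing the multipoles is delicate because of stable timelike trapping. Shlapentokh-Rothman--Van de Moortel \cite{SV} reduced this to exponential sums. They obtained the bound $t^{-5/6+1/23}$ for the full solution, and $t^{-5/6+\epsilon}$ under the exponent pair conjecture. For related problems, see \cite{FKSY} on massive Dirac fields, \cite{Gunara} on the Proca equation and \cite{Sussman} on attractive Coulomb potentials just above the threshold.

Two questions remain. The first is whether the loss is real, that is, whether the full solution is $O(t^{-5/6})$. The second is the effect of rotation, which is left open in \cite{SV}. On Kerr there are growing modes \cite{SR}, so some restriction is needed, but to our knowledge no decay rate is known even in axisymmetry. In this paper we answer the first question in the negative, already on Schwarzschild, and we treat the second in axisymmetry for the whole subextremal range.

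\subsection{Main results}
We fix $\mu>0$ and a Kerr--Newman metric $g$ with mass $M$, rotation parameter $a$ and charge $\mathbf e$, where $a^2+\mathbf e^2<M^2$. Let $r_+$ be the radius of the horizon and let $r_0>r_+$. Let $\mathcal S_0=\{t=\tau(r)\}$ be a spacelike hypersurface which crosses the future horizon transversally and coincides with $\{t=0\}$ for $r\ge r_0$. We consider a real solution of
\begin{equation}\label{KG}
(\Box_g-\mu^2)\phi=0
\end{equation}
whose Cauchy data on $\mathcal S_0$ are smooth up to the horizon and vanish for large $r$. Throughout, we assume:
\begin{equation}\tag{Sym}\label{sym}
\text{either $a=0$, or the data are axisymmetric.}
\end{equation}
We use the advanced time $\ft=t+r_*$, which is regular at the horizon, and $\omega\in\Sp$. The projection on spherical harmonics of degree $\ell$ is denoted by $\Pi_\ell$. Exponent pairs are recalled in Section \ref{secSums}.

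\begin{theorem}\label{thmUpper}
For every $R>r_+$ there is $C$ such that
\[
|\phi(\ft,r,\omega)|\le C\,\ft^{-\frac56+\frac1{25}}\qquad\text{for large $\ft$, }r_+\le r\le R,\ \omega\in\Sp .
\]
More generally, the bound $C_\epsilon\ft^{-\frac56+\frac{\sk}3+\epsilon}$ holds for every $\epsilon>0$ and every exponent pair $(\sk,\sll)$ with $\sll\le\frac23+\frac\sk3$.
\end{theorem}

In Section \ref{secCauchy} we attach to the data a sequence $h_\ell$ of spherical harmonics of degree $\ell$. If the data are supported in $\{r>r_0\}$ and $(\phi_0,\phi_1)=(\phi,\partial_t\phi)|_{t=0}$, then
\begin{equation}\label{moments}
h_\ell=\int u_\ell(r)\,\Pi_\ell\big(\Sigma\,(\phi_1-i\mu\phi_0)\big)\dd r .
\end{equation}
Here $\Sigma$ is the positive weight defined in \eqref{weights}, and $u_\ell$ is the ingoing radial solution at frequency $\mu$. We put $\varpi=\frac32(2\pi M)^{2/3}\mu$.

\begin{theorem}\label{thmModes}
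For every $\ell$ there are constants $A_\ell\ne0$ and $|\Gamma_\ell|<1$, independent of the data, such that, uniformly for $r_+\le r\le R$ and $\omega\in\Sp$,
\[
\Pi_\ell\phi=2\,\ft^{-\frac56}\Re\Big(e^{-i\mu\ft}\,\Psi_\ell(r,\omega)\sum_{q\ge1}q^{\frac13}\Gamma_\ell^{q-1}e^{i\varpi q^{2/3}\ft^{1/3}}\Big)+O(\ft^{-\frac{11}{12}}),
\]
where $\Psi_\ell=-\frac23\sqrt{\varpi/\pi}\,e^{i\pi/4}A_\ell^{-2}\,e^{i\mu r_*}u_\ell(r)\,h_\ell(\omega)$.
\end{theorem}

So the $t^{-5/6}$ law holds for each multipole, also in the presence of rotation. It does not hold for their sum.

\begin{theorem}\label{thmLower}
Assume that
\begin{equation}\label{hyp}
\limsup_{\ell\to\infty}\|h_\ell\|_{L^2(\Sp)}^{1/\ell}>0 .
\end{equation}
Then for every $r\ge r_+$, almost every $\omega\in\Sp$ and every $0<\alpha<\frac13$,
\[
\limsup_{\ft\to\infty}\ \frac{\ft^{5/6}\,|\phi(\ft,r,\omega)|}{\exp\big((\log\log\ft)^\alpha\big)}=+\infty .
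\]
\end{theorem}

\begin{theorem}\label{thmDich}
Assume that the data are supported in a compact subset of $\{r>r_0\}$ whose complement in $(r_+,\infty)\times\Sp$ is connected, for instance in a ball. Then either \eqref{hyp} holds, or all the $h_\ell$ vanish. In the second case $\phi=O(\ft^{-1+\epsilon})$ on $\{r_+\le r\le R\}$ for every $\epsilon>0$.
\end{theorem}

\begin{remark}
The function $u_0$ does not vanish. Hence $h_0\neq0$ if $\phi_0=0$ and $\phi_1\ge0$ is a non zero bump in a small ball, or in a thin solid torus when $a\ne0$. By Theorem \ref{thmDich}, all such data satisfy \eqref{hyp}. Among the data supported in a fixed shell $\{r_0\le r\le R\}$ or $\{r_+\le r\le R\}$, those which violate \eqref{hyp} therefore form a proper Borel subspace, which is a meagre set. Thus \eqref{hyp} is generic.
\end{remark}

\begin{remark}
For $a=0$, Theorem \ref{thmModes} is due to \cite{PSV}, with a better error term, and Theorem \ref{thmUpper} improves the exponent of \cite{SV}. Theorem \ref{thmLower} shows that the $\epsilon$ in the conditional bound of \cite{SV} cannot be removed. We do not prove that bound unconditionally. We also do not treat extremal black holes, or non axisymmetric fields when $a\neq0$.
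\end{remark}

\subsection{Method of proof}
We follow the scheme of \cite{Millet}, which builds on \cite{Hintz,Vasy}. The Cauchy problem is turned into a forcing problem and Fourier transformed in time. The resolvent is shown to be regular away from the threshold. Its leading singularity is then computed from the effective normal operator, a confluent hypergeometric model which governs the joint limit where $r$ tends to infinity and the frequency $\sigma$ tends to the threshold. In our case there are four steps.
\begin{enumerate}
\item We bound the resolvent polynomially in $\sigma$ and $\ell$, except in a window of size $\ell^{-2}$ below $\mu$.
\item With $k^2=\mu^2-\sigma^2$, the effective normal operator is the Coulomb operator $-\partial_r^2+k^2-2\beta/r$. Unlike in \cite{Millet}, rescaling leaves a large parameter $\nu=\beta/k$ in it. We show that the true equation satisfies exactly the connection formula of this model. The singularity is then a geometric series $\sum_q\Gamma^{q-1}e^{2\pi iq\nu}$, where $1-|\Gamma|=\ell^{-4\ell}e^{O(\ell)}$ is of the size of the probability of tunnelling into the black hole. Since this is smaller than any exponential, losses of size $e^{C\ell}$ are harmless.
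\item Stationary phase turns the series into an exponential sum, which we bound with exponent pairs.
\item The $\ell$-th tail has about $\ell^{4\ell}$ significant terms, and most of their frequencies $q^{2/3}$ are rationally independent. At suitable times many terms add up. We detect these times with a Riesz product.
\end{enumerate}
For $a=0$, the geometric series appears in \cite{PSV}. The size of $1-|\Gamma|$ and the use of exponent pairs come from \cite{SV}. Our derivation is different, and no result of these papers is used. The last step adapts the method of Gangadharan \cite{Gan} and Corr\'adi--K\'atai \cite{CK} for the circle problem.

\subsection{Outline of the paper}
\begin{itemize}
\item Sections \ref{secGeom} and \ref{secAnal} introduce the operators and the radial solutions.
\item Section \ref{secCauchy} reduces the Cauchy problem to a forcing problem.
\item Section \ref{secRes} contains the analysis of the resolvent.
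\item In Section \ref{secInv} we return to physical space and prove Theorems \ref{thmUpper} and \ref{thmModes}.
\item Section \ref{secLow} contains the proofs of Theorems \ref{thmLower} and \ref{thmDich}.
\end{itemize}

\section{Geometric framework}\label{secGeom}
\subsection{Kerr--Newman metric}
We use Boyer--Lindquist coordinates and put
\begin{equation}\label{weights}
\Delta=r^2-2Mr+a^2+\mathbf e^2,\qquad m=\frac{(r^2+a^2)^2}{\Delta},\qquad\Sigma=m-a^2\sin^2\theta .
\end{equation}
The largest root of $\Delta$ is $r_+$, and it is simple. For $r>r_+$ we have $\Delta\le r^2+a^2$. Hence $m\ge r^2+a^2$, and $\Sigma$ is positive and comparable to $m$. When $a\ne0$, all functions below are axisymmetric. Equation \eqref{KG} then reads $P\phi=0$, with
\[
P=\Sigma\,\partial_t^2-\partial_r\Delta\partial_r-\Delta_{\Sp}+\mu^2(r^2+a^2\cos^2\theta).
\]
In particular the conserved energy is positive.

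We define $r_*$ and $y$ by $\dd r_*=(r^2+a^2)\dd r/\Delta$ and $\dd y=\dd r/\Delta$, with constants chosen so that $r_*-(r_+^2+a^2)y=O(r-r_+)$. Under \eqref{sym}, smoothness up to the future horizon means smoothness in $(\ft,r,\omega)$ up to $r=r_+$.

\subsection{Spheroidal harmonics}\label{secSph}
Replacing $\partial_t$ by $-i\sigma$ and writing $E=\sigma^2-\mu^2$, we obtain
\[
\hat P(\sigma)=-\partial_r\Delta\partial_r-\sigma^2m+\mu^2r^2+\cL(\sigma),\qquad\cL(\sigma)=-\Delta_{\Sp}+a^2\mu^2+a^2E\sin^2\theta .
\]
For real $\sigma$, the operator $\cL(\sigma)$ is self-adjoint and non negative. Let $\lambda_\ell(\sigma)$, $\ell\ge0$, be its distinct eigenvalues and $\Pi_\ell(\sigma)$ its spectral projections. Then $\Pi_\ell(\mu)=\Pi_\ell$ and $0\le\lambda_\ell'(\sigma)\le2a^2\sigma$ for $\sigma\ge0$.

If $a\ne0$, the eigenvalues are simple, because we work with axisymmetric functions. For $\sigma$ in a compact real interval we have $\lambda_\ell(\sigma)=\ell(\ell+1)+O(1)$, so the gaps are bounded below uniformly in $\ell$. By analytic perturbation theory \cite[Chapter VII]{Kato}, $\lambda_\ell(\sigma)-\ell(\ell+1)$ and $\Pi_\ell(\sigma)$ are holomorphic and uniformly bounded in a complex neighborhood of the interval which does not depend on $\ell$. There, commuting with $\cL(\sigma)$ gives $\|\Pi_\ell(\sigma)g\|_{H^2}=O((1+\ell)^{-N})$ for smooth $g$ and every $N$.

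\section{Analytic framework}\label{secAnal}
\subsection{Notation}
We fix a large radius $R$. Constants may depend on $R$, on the parameters, on the data and on any fixed exponent, but not on $\ell$, $\sigma$ or time. We put
\[
L=\ell+1,\qquad\gamma=\gamma_\ell=L^{-4L},\qquad\eta=\mu-\sigma .
\]
We write $F\la B$ if $|F|\le e^{CL}B$ for some constant $C$. We write $F=\cO(B)$ if $(\eta\partial_\eta)^jF\la B$ for every $j\ge0$. We often use that $\sum_\ell e^{CL}\gamma_\ell^\epsilon<\infty$ for all $C$ and all $\epsilon>0$. Finally, $\chi\in C_c^\infty((-2,2))$ is equal to $1$ on $[-1,1]$.

\subsection{The radial equation}
Replace $\cL(\sigma)$ by a number $\lambda$, and put $n=2+|\sigma|^2+|\lambda|$. With $D=\Delta\partial_r=\partial_y$, the homogeneous equation becomes
\begin{equation}\label{radial}
D^2u+Uu=0,\qquad U=\sigma^2(r^2+a^2)^2-\Delta(\mu^2r^2+\lambda).
\end{equation}
We write $\|u\|_r=(|u(r)|^2+|Du(r)|^2)^{1/2}$. The Wronskian $W(u_1,u_2)=u_1Du_2-u_2Du_1$ of two solutions is constant. For real parameters, so is the flux $J(u)=\Im(\bar uDu)$.

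Let $\varsigma=(r_+^2+a^2)\sigma$. Near the horizon, $U-\varsigma^2=O(n(r-r_+))$ decays exponentially as $y\to-\infty$. For small $|\Im\sigma|$, Volterra iteration gives an ingoing solution $u_+$, holomorphic in $(\sigma,\lambda)$, with
\begin{equation}\label{horizon}
e^{i\varsigma y}u_+=1+O(n(r-r_+)),\qquad e^{i\varsigma y}Du_+=-i\varsigma+O(n(r-r_+))\qquad(r-r_+\le n^{-1}).
\end{equation}
For real parameters $J(u_+)=-\varsigma$. We denote by $u_\ell$ the solution $u_+$ at $\sigma=\mu$, $\lambda=\lambda_\ell(\mu)$.

For large $r$ we use $v=\Delta^{1/2}u$, which solves $v''+pv=0$ with $p=(U+M^2-a^2-\mathbf e^2)/\Delta^2$. Expanding at infinity, for complex $|r|\ge R$,
\begin{equation}\label{liouville}
p=p_0+O(n|r|^{-2}),\qquad p_0=E+\frac{2\beta}r,\qquad\beta=M(\mu^2+2E).
\end{equation}
The effective normal operator is $-\partial_r^2-p_0$.

Let $\sigma\ge0$ and $\sigma\ne\mu$. Put $k=\sqrt{-E}$ if $E<0$, $k=-i\sqrt E$ if $E>0$, and $\nu=\beta/k$. By \cite[Chapter 7, \S2]{Olver}, there is a solution $u_\infty$, locally holomorphic in the parameters, with
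\begin{equation}\label{jost}
\Delta^{1/2}u_\infty\sim e^{-kr}r^\nu\qquad(|r|\to\infty,\ |\arg(kr)|<3\pi/2).
\end{equation}
This relation can be differentiated. If $u$ is a solution which is not proportional to $u_+$, we define the Green function
\[
G[u](r,r')=\frac{u_+(\min(r,r'))\,u(\max(r,r'))}{W(u,u_+)} .
\]
The difference $u_2/W(u_2,u_+)-u_1/W(u_1,u_+)$ is a multiple of $u_+$. Taking its Wronskian with $u_1$ gives
\begin{equation}\label{rankone}
G[u_2]-G[u_1]=\frac{W(u_1,u_2)}{W(u_1,u_+)W(u_2,u_+)}\;u_+\otimes u_+ .
\end{equation}
The resolvent kernel is $G=G[u_\infty]$. It is well defined for $\lambda\ge0$. Indeed, $J(u_\infty)\ge0>J(u_+)$ if $\sigma>0$. If $\sigma=0$, then $U<0$, and integration by parts shows that $u_+$ and $u_\infty$ are independent.

\subsection{Solutions near infinity}
\begin{lemma}\label{lemLG}
There are $\delta_0>0$ and $C_0$ with the following property. Let $(\sigma,\lambda)\in\C^2$ and $X\ge C_0n^2$. Consider the ray $r=X+e^{i\alpha}s$, $s\ge0$, in one of the following cases:
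\begin{enumerate}
\item[(i)] $\alpha=2\pi/3$, and $E=0$ or $|\arg E|\le\delta_0$;
\item[(ii)] $\alpha=2\pi/3$, $|\arg(-E)|\le\delta_0$ and $|E|X\le\delta_0$;
\item[(iii)] $\alpha=0$, $|\arg(-E)|\le\delta_0$ and $|E|X\ge C_0(1+|\beta|)$.
\end{enumerate}
Take the principal branch of $\sqrt{p_0}$ at $r=X$ in (i) and (ii), and $\sqrt{p_0}=i\sqrt{-p_0}$ in (iii). Then $v''+pv=0$ has a unique solution such that, along the ray,
\[
v=p_0^{-1/4}e^{i\int_X^r\sqrt{p_0}}\big(1+O(n|r|^{-1/2})\big),\qquad v'=ip_0^{1/4}e^{i\int_X^r\sqrt{p_0}}\big(1+O(n|r|^{-1/2})\big).
\]
It is holomorphic in the parameters in the interior of these regions.
\end{lemma}
\begin{proof}
We use the Liouville--Green theorem \cite[Chapter 6, Theorem 11.1]{Olver}. If $\Re(i\int\sqrt{p_0})$ decreases along the path, it provides such a solution by Volterra iteration, with relative error $O(e^{\mathcal V}-1)$, where
\[
\mathcal V=\int_r^\infty\Big(|p-p_0||p_0|^{-1/2}+\big|p_0^{-1/4}(p_0^{-1/4})''\big|\Big)|\!\dd r| .
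\]
The derivative has the additional relative error $O(|p_0'||p_0|^{-3/2})$.

We claim that $|p_0|\gtrsim|E|+(1+|\beta|)/|r|$ on the ray. In (iii), $E$ dominates. In (i), the two terms of $p_0$ lie in a sector of opening about $2\pi/3$. In (ii), the term $2\beta/r$ dominates for $|r|\le\delta_0^{1/2}/|E|$. On the rest of the ray, $\arg r$ is close to $2\pi/3$, so the two terms make an angle close to $\pi/3$. This proves the claim, and gives $\mathcal V\lesssim n|r|^{-1/2}$.

In (i) and (ii), $\arg p_0$ stays close to $[-\pi,0]$. Thus $\arg(ie^{i\alpha}\sqrt{p_0})$ stays close to $[2\pi/3,7\pi/6]$, which gives the monotonicity. In (iii) the monotonicity is clear. The iteration converges uniformly, which gives holomorphy. Uniqueness holds because $v$ is recessive along the ray.
\end{proof}
For real $E\neq0$, the solutions of (i) and (iii) are multiples of $\Delta^{1/2}u_\infty$, which is also recessive along the ray. The solution of (ii) is not.

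\section{Cauchy problem}\label{secCauchy}
Let $\chi_0$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. We put $\tilde\phi=\chi_0(t-\tau(r))\phi$ and $f=P\tilde\phi$. By finite speed of propagation, $f$ is smooth and compactly supported in $\R_\ft\times[r_+,R)\times\Sp$ if $R$ is large. On $\{r\le R\}$ we have $\tilde\phi=\phi$ for large $\ft$. The Fourier transform of $f$ is
\[
\hat f(\sigma)=\int e^{i\sigma t}f\dd t=e^{-i\sigma r_*}\tilde f(\sigma),
\]
where $\tilde f$ is entire with values in $C^\infty([r_+,R]\times\Sp)$ and decreases rapidly on horizontal strips. We define
\[
h_\ell=\int_{r_+}^Ru_\ell\,\Pi_\ell\hat f(\mu)\dd r .
\]
If $\chi_0$ is replaced by another cutoff or by the Heaviside function, then $\hat f(\mu)$ changes by $\hat P(\mu)(e^{-i\mu r_*}g)$. Here $g$ is smooth up to the horizon and vanishes for large $r$. Integrating by parts, we see that $h_\ell$ does not change. The Heaviside function gives \eqref{moments}.

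For $\sigma>0$, $\sigma\ne\mu$, we consider
\begin{equation}\label{defrho}
\rho(\sigma,r,\cdot)=e^{i\sigma r_*(r)}\sum_\ell\int_{r_+}^RG(\sigma,\lambda_\ell(\sigma);r,r')\,\Pi_\ell(\sigma)\hat f(\sigma,r',\cdot)\dd r' .
\end{equation}
We show in Proposition \ref{propRep} that this is the Fourier transform of $\tilde\phi$ with respect to $\ft$.

\section{Boundedness and regularity of the resolvent}\label{secRes}
We fix a large constant $C_1$ and then a small constant $c_1$, and we put
\[
\cZ_\ell=\big\{\sigma>0:\ 0\le-E\le\min(\mu^2/2,\,C_1L^{-2})\big\},\qquad Y=\max(2R,c_1L^2).
\]
Let $u_Y$ be the solution with $u_Y(Y)=0$ and $Du_Y(Y)=1$, and define $u_R$ in the same way at $R$. For real $\sigma\neq0$, the solution $u_Y$ is real, so $G_Y=G[u_Y]$ is well defined.

\subsection{Polynomial bounds}
\begin{prop}\label{propPoly}
Let $\sigma\ge0$ and $\lambda\ge0$ be in one of the following cases:
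\begin{enumerate}
\item[(a)] $\sigma>\mu$;
\item[(b)] $\sigma<\mu$, $\sigma\notin\cZ_\ell$ and $\lambda=\lambda_\ell(\sigma)$;
\item[(c)] $\sigma\in\cZ_\ell$ and $\lambda=\lambda_\ell(\sigma)$, with $G$ replaced by $G_Y$.
\end{enumerate}
Put $d=\min(1,E)$ in (a) and $d=1$ otherwise. Then $G$ extends holomorphically to the ball of radius $dn^{-C}$ around $(\sigma,\lambda)$. On this ball,
\[
\big|e^{i\sigma r_*(r)}G(r,r')e^{-i\sigma r_*(r')}\big|\le n^C(r'-r_+)^{-1/2},\qquad r,r'\in(r_+,R].
\]
\end{prop}
\begin{proof}
In (b) and (c), bounded values of $n$ are covered by compactness and by the end of Step 4. So in these cases we assume that $n\sim\lambda\sim L^2$ is large.

\emph{Step 1: sign of $U$.} In (a), $U=Er^4+2M\mu^2r^3+\dots$ is positive at $r_+$ and at infinity. The sum of its roots is negative, so it changes sign at most twice on $(r_+,\infty)$.

In (b) and (c), $U$ decreases on $[r_+,R]$ and is negative at $R$. For $r\ge R$ we have $U/\Delta\le Er^2+Cr-\lambda$. In (b), this is at most $C^2/(4|E|)-\lambda$, which is negative by the choice of $C_1$. In (c), it is negative for $r\le Y$ by the choice of $c_1$.

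Let $I=[r_1,X]$, where $r_1=r_++cn^{-3}$ with $c$ small, $X=Cn^2$ in (a) and (b), and $X=Y$ in (c). In all cases, $U\le0$ on a subinterval $I_b$ of $I$, possibly empty, and $U\ge0$ on the rest of $I$. In (b) and (c), $X\in I_b$. The length of $I$ in the variable $y$ is $O(\log n)$.

\emph{Step 2: boundary conditions.} Let $\Lambda_+=(Du_+/u_+)(r_1)$. By \eqref{horizon} and the conservation of the flux, $\Lambda_+=-i\varsigma+O(n^{-2})$ and $-\Im\Lambda_+\gtrsim\sigma$. In (a) and (b), let $\Lambda_\infty=(Du_\infty/u_\infty)(X)$. By \eqref{horizon} and Lemma \ref{lemLG}, both numbers are holomorphic and bounded by $n^C$ on a ball of radius $dn^{-C}$. Moreover $\Im\Lambda_\infty\gtrsim1$ in (a), and $\Lambda_\infty\le0$ in (b). On $I\times I$, the kernel $G$ is the Green function of
\begin{equation}\label{bvp}
-D^2u-Uu=F,\qquad Du(r_1)=\Lambda_+u(r_1),\qquad Du(X)=\Lambda_\infty u(X).
\end{equation}
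In (c), the last condition is replaced by $u(X)=0$.

\emph{Step 3: real parameters.} Let $\|F\|$ be the norm in $L^1(I,\!\dd y)$. We claim that $\|u\|_\infty\le n^C\|F\|$, so that $|G|\le n^C$ on $I\times I$. Multiplying \eqref{bvp} by $\bar u$ gives
\begin{equation}\label{green}
\int_I(|Du|^2-U|u|^2)\dd y+\Lambda_+|u(r_1)|^2-\Lambda_\infty|u(X)|^2=\int_IF\bar u\dd y ,
\end{equation}
where the term at $X$ is absent in (c).

Suppose first that we are in (b) and $\sigma\le1/n$. Then $-U\ge c\Delta-Cn^{-2}$. The real part of \eqref{green} gives
\[
\int_I|Du|^2\dd y+\int_I|u|^2\dd r\lesssim\|F\|\|u\|_\infty+n^{-2}\log n\,\|u\|_\infty^2 .
\]
The left side is $\gtrsim\|u\|_\infty^2/\log n$, and the claim follows.

Otherwise $\sigma\gtrsim1/n$. Put $\Theta=\|F\|\|u\|_\infty+\|F\|^2$. The imaginary part of \eqref{green} gives $\|u\|_{r_1}^2\le n^C\Theta$, and also $\|u\|_X^2\le n^C\Theta$ in (a). Where $U\ge0$, the quantity $\mathcal E=|Du|^2+(U+1)|u|^2$ satisfies
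\[
|D\mathcal E|\le\big(|D\log(U+1)|+1\big)\mathcal E+2|F|\mathcal E^{1/2}.
\]
Since $U$ is a polynomial of degree at most $4$, the coefficient of $\mathcal E$ has integral $O(\log n)$. Starting from the endpoints of $I$, Gronwall's lemma gives $\|u\|_r^2\le n^C\Theta$ on the closure of $I\setminus I_b$.

We now multiply the equation by $\bar u$ and integrate over $I_b$ only. Each boundary term is either bounded by $n^C\Theta$ or, at $X$ in (b) and (c), has the favorable sign. Thus $\int_{I_b}|Du|^2\dd y\le n^C\Theta$. We obtain $\|u\|_\infty^2\le n^C\Theta$, which proves the claim.

\emph{Step 4: complex parameters and the horizon.} Moving $(\sigma,\lambda)$ by $dn^{-C'}$ changes $U$, $\Lambda_+$ and $\Lambda_\infty$ by at most $n^{C-C'}$, by Cauchy's estimates. For large $C'$, a Neumann series extends the bound $|G|\le n^C$ on $I\times I$ to this ball. The factors $e^{\pm i\sigma r_*}$ are bounded on $[r_1,R]$.

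If only one of $r,r'$ is below $r_1$, then $G$ is a multiple of $u_+$ in that variable, and we use \eqref{horizon}. If both are, note that $\tilde u=u_\infty/W(u_\infty,u_+)$ satisfies $\|\tilde u\|_{r_1}\le n^C$, because $G(r_1,r_1)=u_+\tilde u(r_1)$ and $W(\tilde u,u_+)=1$. In (c) we read $u_Y$ for $u_\infty$. Volterra iteration gives $|\tilde u|\le n^C(1+|y|)e^{|y\Im\varsigma|}$ for $r\le r_1$. In every case the conjugated kernel is at most $n^C(1+|y(r')|)e^{4|y(r')\Im\varsigma|}\lesssim n^C(r'-r_+)^{-1/2}$.
\end{proof}

\subsection{The trapping window}
From now on $\lambda=\lambda_\ell(\sigma)$.

\begin{lemma}\label{lemBarrier}
Let $\sigma\in\C$ be within distance $cL^{-2}$ of $\cZ_\ell$, with $c$ small.
\begin{enumerate}
\item[(1)] We have $e^{i\sigma r_*}u_+\la1$ on $(r_+,R]$ and $\|u_+\|_R\la1$. For $r$ in a compact subset of $(r_+,R]$, every solution satisfies $\|u\|_r\la\|u\|_R$.
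\item[(2)] Every solution satisfies $\|u\|_Y\la\gamma^{-1/2}\|u\|_R$ and $\|u\|_R\la\gamma^{-1/2}\|u\|_Y$.
\item[(3)] If $\sigma\in\cZ_\ell$, then $\|u_R\|_Y\ga\gamma^{-1/2}$ and $\|u_Y\|_R\ga\gamma^{-1/2}$. Moreover $|W(u,u_+)|\ga\|u\|_R$ for every real solution $u$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $L$ is large. On $[r_++n^{-1},R]$ we have $|U|\lesssim N^2$ with $N=1+L\sqrt\Delta$, and $\int(N+|D\log N|)\dd y=O(L)$. Gronwall's lemma for $N|u|+|Du|$ and \eqref{horizon} give (1).

On $[R,Y]$ we have $r^2/\Delta=1+O(1/r)$ and $-U/\Delta=L^2+O(L+r)$. Hence $z_\pm=Lu\pm r^{-1}Du$ satisfy
\[
|r\partial_rz_\pm\mp Lz_\pm|\le\kappa\,(|z_+|+|z_-|),\qquad\kappa=C\Big(1+\frac Lr+\frac rL\Big),\qquad\int_R^Y\kappa\,\frac{\dd r}r=O(L).
\]
Since $(Y/R)^L=\gamma^{-1/2}e^{O(L)}$, Gronwall's lemma gives (2).

As $R$ is large and $c_1$ is small, $\kappa\le L/10$. So the cone $|z_-|\le|z_+|$ is preserved as $r$ increases, and in this cone $r\partial_r|z_+|\ge(L-2\kappa)|z_+|$. The solution $u_R$ starts in the cone, which gives the bound on $\|u_R\|_Y$. The bound on $\|u_Y\|_R$ is obtained in the same way, with $r$ decreasing and $z_\pm$ exchanged. Finally, we have the identity
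\begin{equation}\label{basis}
W(u_1,\bar u_1)\,u=W(u,\bar u_1)\,u_1-W(u,u_1)\,\bar u_1 .
\end{equation}
For $u_1=u_+$ we have $W(u_1,\bar u_1)=2i\varsigma$, and the two Wronskians on the right have the same modulus if $u$ is real. The last claim follows from (1).
\end{proof}

By the lemma and Cauchy's estimates, on $\cZ_\ell$,
\begin{equation}\label{DY}
|u_+(Y)|=|W(u_Y,u_+)|\ga\gamma^{-1/2},\qquad\|\partial_\sigma^ju_+\|_Y\la\gamma^{-1/2}\quad(j\ge0).
\end{equation}
By \eqref{rankone}, for $\sigma\in\cZ_\ell\setminus\{\mu\}$,
\begin{equation}\label{defc}
G=G_Y+\mathfrak c\;u_+\otimes u_+,\qquad\mathfrak c=\frac{W(u_Y,u_\infty)}{W(u_Y,u_+)W(u_\infty,u_+)} .
\end{equation}
We fix a large constant $C_2$, to be specified in Section \ref{secSums}, and we put $\eta_\ell=e^{-C_2L}$. We first treat the part of the window where $\eta\ge\eta_\ell$.

\begin{lemma}\label{lemMid}
On $\cZ_\ell\cap\{\eta\ge\eta_\ell\}$ we have $\mathfrak c\la1$, $\int|\mathfrak c|\dd\sigma\la\gamma^{1/2}$ and $\int|\partial_\sigma\mathfrak c|\dd\sigma\la1$.
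\end{lemma}
\begin{proof}
Normalize the real solution $u_\infty$ by $\|u_\infty\|_Y=1$. Let $\theta_\infty$ and $\theta_R$ be the polar angles of the vectors $(u,Du)(Y)$ for $u=u_\infty$ and $u=u_R$. Put $\vartheta=\theta_\infty-\theta_R$ and $\dot m=\partial_\sigma(U/\Delta)$. By Section \ref{secSph}, $\dot m\ge2\sigma r^2$. The identity $\partial_rW(u,\partial_\sigma u)=-\dot mu^2$ gives
\[
\partial_\sigma\theta_\infty=\int_Y^\infty\dot mu_\infty^2\dd r,\qquad-\partial_\sigma\theta_R=\|u_R\|_Y^{-2}\int_R^Y\dot mu_R^2\dd r .
\]
Keeping only $[Y,Y+1]$ in the first integral, we get $\partial_\sigma\vartheta\ge\partial_\sigma\theta_\infty\ga1$.

We have $|u_\infty(R)|=|W(u_R,u_\infty)|=\|u_R\|_Y|\sin\vartheta|$. Lemma \ref{lemBarrier}(2) also gives $\|u_\infty\|_R\ga\gamma^{1/2}$. By Lemma \ref{lemBarrier}(3), we deduce
\[
|W(u_\infty,u_+)|\ga\gamma^{-1/2}(\gamma+|\sin\vartheta|).
\]
Evaluating all the Wronskians in \eqref{defc} at $Y$ and using \eqref{DY}, we obtain
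\[
\mathfrak c\la\frac\gamma{\gamma+|\sin\vartheta|},\qquad\partial_\sigma\mathfrak c\la\frac{\gamma\,\partial_\sigma\vartheta}{(\gamma+|\sin\vartheta|)^2}.
\]
After changing variables from $\sigma$ to $\vartheta$, it remains to show that $\vartheta$ varies by $\la1$.

If $\sin\vartheta$ vanishes at $j$ values of $\sigma$, then by Sturm comparison $u_\infty$ has at least $j-1$ zeros in $(R,\infty)$ at the largest of these values. There are no zeros beyond $r=C/\eta_\ell$, where $U<0$. Consecutive zeros are $\gtrsim1/L$ apart, since $|p|\lesssim L^2$. Hence $j\la1$.
\end{proof}

\subsection{The singularity at $\sigma=\mu$}
Let $X=CL^4\ge\max(Y,C_0n^2)$ and $|E|\le X^{-2}$. Assume that $E=0$ or $|\arg(-E)|\le\delta_0$. With $v$ given by Lemma \ref{lemLG}(i) or (ii), we define
\[
w=\Delta^{-1/2}\,v\,\exp\Big(i\int_0^X\sqrt{p_0}\dd r\Big).
\]
For real $E$, this solution is characterized by its behavior at infinity in the direction $e^{2\pi i/3}$. By Cauchy's theorem, it does not change if $X$ is replaced by any $X_1\in[X,|E|^{-1/2}]$. For real $\sigma$ we put
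\[
A=W(w,u_+),\qquad\Gamma=i\,W(\bar w,u_+)/A .
\]
Their values at $\sigma=\mu$ are the constants $A_\ell$ and $\Gamma_\ell$ of Theorem \ref{thmModes}.

\begin{prop}\label{propThr}
Let $E<0$ be real with $|E|\le cX^{-2}$. Then $u_\infty$ is a multiple of $w-ie^{2\pi i\nu}\bar w$, and
\begin{equation}\label{series}
\mathfrak c=\cO(\gamma)-\frac{2J(w)}{A^2}\sum_{q\ge1}\Gamma^{q-1}e^{2\pi iq\nu}.
\end{equation}
We have $J(w)\in[\frac12,2]$, $A=\cO(\gamma^{-1/2})$, $A^{-1}=\cO(\gamma^{1/2})$, $J(w)=\cO(1)$, $\Gamma=\cO(1)$ and
\begin{equation}\label{absorb}
1-|\Gamma|^2=4\varsigma J(w)|A|^{-2}.
\end{equation}
At $\sigma=\mu$ we have $J(w)=1$, and
\begin{equation}\label{holder}
|J(w)-1|+|\Gamma-\Gamma_\ell|+\gamma^{1/2}|A-A_\ell|\la\eta^{1/8}.
\end{equation}
\end{prop}
\begin{proof}
\emph{Connection formula.} We compute $W(u_\infty,w)$ at infinity on the ray, using \eqref{jost}. In the upper half plane $\Im p_0<0$, so $p_0$ tends to $k^2e^{-i\pi}$. Deform the path of $\int_0^r\sqrt{p_0}$ so that it follows the upper side of the real axis to $+\infty$ and then a large arc. Up to the turning point $2\beta/k^2$ we get
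\[
\int_0^{2\beta/k^2}\sqrt{2\beta/r-k^2}\dd r=\pi\nu .
\]
On the real axis beyond the turning point, $i\sqrt{p_0}$ is real. At infinity, $i\sqrt{p_0}=k-\nu/r+O(r^{-2})$. Therefore, along the ray,
\[
\Delta^{1/2}w\sim C'e^{i\pi/4+i\pi\nu}e^{kr}r^{-\nu}\qquad\text{with }C'>0 ,
\]
and $W(u_\infty,w)=2kC'e^{i\pi/4+i\pi\nu}$. Lemma \ref{lemLG} at $r=X$ gives $J(w)=1+O(nX^{-1/2})\in[\frac12,2]$. At $E=0$ we can let $X\to\infty$, so that $J(w)=1$. Since $u_\infty$ is real on the real axis, \eqref{basis} with $u_1=w$ shows that it is a multiple of $w-ie^{2\pi i\nu}\bar w$.

\emph{Symbol estimates.} Let $\beta_0=Mμ^2$ and $X\le X_1\le|E|^{-1/2}$, with $E$ possibly complex. Write $v''+pv=0$ as a system for $\big((2\beta_0/r)^{1/4}v,\ (r/2\beta_0)^{1/4}v'\big)$. Its matrix is real antisymmetric, up to an error of norm at most $\frac1{4r}+C\sqrt r\,|p-2\beta_0/r|$. By \eqref{liouville},
\[
\int_Y^{X_1}\sqrt r\,|p-2\beta_0/r|\dd r\lesssim|E|X_1^{3/2}+L^2Y^{-1/2}\lesssim L .
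\]
So the propagator from $r$ to $r'$ has norm $\la(r/r')^{1/4}$ for $Y\le r'\le r\le X_1$.

Take $X_1=X$. Since $\Im\int_0^X\sqrt{p_0}=O(1)$, we get $\|w\|_Y\la1$ for complex $E$ in the sector. By Cauchy's estimates, $w(Y)$ and $Dw(Y)$ are $\cO(1)$ for real $\eta$. With \eqref{DY}, both $A$ and $W(\bar w,u_+)$ are $\cO(\gamma^{-1/2})$.

Now write $u_+$ in the basis $w,\bar w$ by \eqref{basis}, where $W(w,\bar w)=-2iJ(w)$. Computing its flux gives $|A|^2-|W(\bar w,u_+)|^2=4\varsigma J(w)$, which is \eqref{absorb}. The same formula then gives $\|u_+\|_Y\la|A|$. Thus $|A|\ga\gamma^{-1/2}$ by \eqref{DY}, and the symbol estimates follow.

\emph{The series.} Applying \eqref{rankone} to the pairs $(u_Y,w)$ and $(w,u_\infty)$, we get
\[
\mathfrak c=\frac{W(u_Y,w)}{W(u_Y,u_+)A}-\frac{2J(w)\,e^{2\pi i\nu}}{A^2(1-\Gamma e^{2\pi i\nu})}.
\]
The first term is $\cO(\gamma)$, and $|\Gamma|<1$. This proves \eqref{series}.

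\emph{The limit $\eta\to0$.} Take $X_1=|E|^{-1/2}$. By Lemma \ref{lemLG}, the values at $X_1$ of the unknowns of the system, for $w$ at $\sigma$ and at $\mu$, differ by $O(L^2X_1^{-1/2}+\eta X_1^{3/2})=O(L^2\eta^{1/4})$. The two functions $p$ differ by $O(\eta)$, so the two systems differ by $O(\eta X_1^{3/2})$ in $L^1$. By Duhamel's formula, the Cauchy data at $Y$ differ by $\la\eta^{1/4}X_1^{1/4}\lesssim\eta^{1/8}$. Together with \eqref{DY}, this gives \eqref{holder}.
\end{proof}

\subsection{Decomposition of $\rho$}
Put $b=M\mu^{3/2}/\sqrt2$. Then $\varpi=3(\pi b)^{2/3}$, and $\nu=b\eta^{-1/2}(1+O(\eta))$, where the last factor is analytic in $\eta$.

By \eqref{absorb}, there is $\ell_0$ such that $|\Gamma|\ge\frac12$ for $\ell\ge\ell_0$. In this case we write $\Gamma=e^{-\mathfrak g+i\vartheta}$, so that $\mathfrak g=\cO(\gamma)$ and $\mathfrak g\ga\gamma$. On an interval $[H/C,CH]$ we choose the branch with $|\vartheta(H)|\le\pi$, and then $\vartheta=\cO(1)$. For $\ell<\ell_0$ we have $|\Gamma|\le1-c$, and we put $\vartheta=0$. In both cases let $\Phi=2\pi\nu+\vartheta$. By taking $C_2$ large, we can arrange the following for all $\ell$ and all $H\le4\eta_\ell$:
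\begin{equation}\label{close}
\xi\mapsto H^{1/2}\Phi(H\xi)\ \text{ is as close as we wish to }2\pi b\,\xi^{-1/2}\text{ in }C^N([1/C,C]).
\end{equation}
Here $N$ and $C$ are any constants fixed in advance.

\begin{prop}\label{propDec}
For $\sigma>0$ we have $\rho=\rho_{\rm reg}+\sum_\ell\rho_\ell$. All norms below are those of $C([r_+,R];H^2(\Sp))$.
\begin{enumerate}
\item[(1)] $\rho_{\rm reg}$ is integrable in $\sigma$, and $\int_0^\infty e^{-i\sigma t}\rho_{\rm reg}\dd\sigma=O(\langle t\rangle^{-1+\epsilon})$ for every $\epsilon>0$.
\item[(2)] $\rho_\ell$ is supported in $0<\eta<2\eta_\ell$ and has $L^1$ norm $\la\gamma^{1/2}$. We have
\[
\rho_\ell=V_\ell\sum_{q\ge1}\Gamma^{q-1}e^{2\pi iq\nu},\qquad V_\ell=-\chi(\eta/\eta_\ell)\,\frac{2J(w)}{A^2}\,e^{i\sigma r_*}u_+(r)\int u_+\Pi_\ell(\sigma)\hat f\dd r' .
\]
Moreover $V_\ell=\cO(\gamma)$, $V_\ell(0)=-2A_\ell^{-2}e^{i\mu r_*}u_\ell h_\ell$ and $V_\ell(\eta)-V_\ell(0)\la\gamma\eta^{1/8}$.
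\end{enumerate}
\end{prop}
\begin{proof}
We define $\rho_\ell$ by the formula in (2). By Lemma \ref{lemBarrier}(1), the factor $e^{i\sigma r_*}u_+\int u_+\Pi_\ell(\sigma)\hat f\dd r'$ is holomorphic and $\la1$ within distance $cL^{-2}$ of $\cZ_\ell$. So the bounds on $V_\ell$ follow from Proposition \ref{propThr}. For $\ell\ge\ell_0$ we have $\rho_\ell\la\gamma/(\gamma+|\sin(\Phi/2)|)$. By \eqref{close}, $|\Phi'|\sim H^{-3/2}$ on $[H,2H]$, so the integral over this interval is $\la\gamma^{1/2}H$. For $\ell<\ell_0$, $\rho_\ell$ is bounded. This proves (2).

For (1), we use two elementary facts. First, the Fourier transform of a function is bounded by its $L^1$ norm, and also by its total variation divided by $|t|$. Second, if $|g|\le B$ and $|g'|\le B/|\eta|$ on a bounded interval, then the Fourier transform of its restriction to that interval is $O(B\log(2+|t|)/\langle t\rangle)$. This follows by removing $\{|\eta|\le1/|t|\}$.

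Consider first $\sigma\le2\mu$. By Proposition \ref{propPoly} and Section \ref{secSph}, the second fact applies with $B=O(L^{-N})$ to the $\ell$-th term of \eqref{defrho} outside $\cZ_\ell$, and to the contribution of $G_Y$ inside $\cZ_\ell$. It applies with $B\la\gamma$ to the term $\cO(\gamma)$ of \eqref{series}, multiplied by $\chi(\eta/\eta_\ell)$. By Lemma \ref{lemMid} and the first fact, the contribution of $(1-\chi(\eta/\eta_\ell))\mathfrak c$ is $\la\min(\gamma^{1/2},|t|^{-1})\le\gamma^{\epsilon/2}|t|^{-1+\epsilon}$. All these bounds are summable in $\ell$.

For $\sigma\ge2\mu$, let $K(\sigma,\lambda;r,r')$ be the conjugated kernel of Proposition \ref{propPoly}(a), multiplied by $(1+\lambda)^{-N}$. For $N$ large, $K$ and $\partial_\sigma K$ have norm $O(\sigma^C(r'-r_+)^{-1/2})$ in $H^2((0,\infty)_\lambda)$. We extend them to $\lambda\in\R$ with the same bounds. Then
\[
\rho=(1+\cL)^{-1}\int K(\sigma,\cL;r,r')\,(1+\cL)^{N+1}\tilde f\dd r',\qquad K(\sigma,\cL)=\frac1{2\pi}\int\hat K(\sigma,s)\,e^{is\cL(\sigma)}\dd s ,
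\]
where $\hat K$ is the Fourier transform in $\lambda$. Duhamel's formula gives $\|\partial_\sigma e^{is\cL}\|\le2a^2\sigma|s|$, and $\int\langle s\rangle|\hat K|\dd s\lesssim\|K\|_{H^2}$. Hence $K(\sigma,\cL)$ and its $\sigma$-derivative are polynomially bounded on $L^2(\Sp)$. Since $\tilde f$ decreases rapidly, so do $\rho$ and $\partial_\sigma\rho$, and the first fact applies.
\end{proof}

\section{Inverse Fourier transform}\label{secInv}
\subsection{Representation formula}
\begin{prop}\label{propRep}
For $r_+\le r\le R$ we have $\tilde\phi(\ft,r,\omega)=\frac1\pi\Re\int_0^\infty e^{-i\sigma\ft}\rho(\sigma,r,\omega)\dd\sigma$.
\end{prop}
\begin{proof}
The operator $\cL(\sigma)$ is not self-adjoint for complex $\sigma$, so we use damping instead of a complex contour. Let $\phi_\epsilon$ be the solution of $(P+\epsilon m\partial_t)\phi_\epsilon=f$ which vanishes for $t\ll0$. The norm of $\Sigma^{-1/2}f(t)$ in $L^2(\!\dd r\dd\omega)$ decays exponentially in $t$. By the energy identity, the energy of $\phi_\epsilon$ is bounded uniformly in $t$ and $\epsilon$, and $\partial_t\phi_\epsilon\in L^2(m\dd t\dd r\dd\omega)$. We also have $P(\phi_\epsilon-\tilde\phi)=-\epsilon m\partial_t\phi_\epsilon$. Hence, on any compact shell in $\{r_+<r\le R\}$, $\phi_\epsilon\to\tilde\phi$ as $L^2$-valued tempered distributions in $t$.

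For almost every $\sigma>0$, the function $\Pi_\ell(\sigma)\hat\phi_\epsilon(\sigma)$ belongs to $L^2(m\dd r\dd\omega)$. It solves the radial equation with source $\Pi_\ell(\sigma)\hat f$, with $\lambda=\lambda_\ell(\sigma)$, and with $\sigma^2$ replaced by $\sigma^2+i\epsilon\sigma$. For this parameter, the only square integrable solutions of the homogeneous equation at the two ends are multiples of $u_+$ and $u_\infty$. So the function is given by the kernel $G(\sqrt{\sigma^2+i\epsilon\sigma},\lambda_\ell(\sigma))$. This kernel converges as $\epsilon\to0$, locally uniformly in $\sigma\ne0,\mu$.

For a test function $g(\sigma,r,\omega)$, the series $\sum_\ell\Pi_\ell(\sigma)g$ converges in $L^2$ with all its $\sigma$-derivatives. We conclude that the two sides of the claimed formula have the same Fourier transform outside $\{0,\pm\mu\}$. Their difference is therefore a finite sum of terms $t^je^{i\sigma_0t}g_j(r,\omega)$ with $\sigma_0\in\{0,\pm\mu\}$.

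As in \cite{Hintz,Millet}, we now use causality. The left side vanishes for $t\ll0$. The right side tends to zero as $t\to-\infty$, because $\rho$ is integrable. So the difference is zero. The formula extends to $r=r_+$ by continuity.
\end{proof}

In the rest of the paper we fix $(r,\omega)$ and write $t$ for $\ft$. We use the usual non-stationary and stationary phase estimates \cite[Theorems 7.7.1 and 7.7.5]{Hor}. We also use a partition of unity $\sum_H\chi_1(\eta/H)=1$ on $(0,\infty)$, where $H$ is dyadic and $\chi_1\in C_c^\infty((\frac12,2))$.

\subsection{Exponential sums}\label{secSums}
Following \cite{GK}, a pair $0\le\sk\le\frac12\le\sll\le1$ is an \emph{exponent pair} if, for every $s>0$, there are $N$ and $\delta>0$ with the following property. Let $\mathcal T>0$ and $Q>0$. Let $F$ be a real function on a subinterval of $[Q,2Q]$ such that $F^{(j+1)}$ agrees with the $j$-th derivative of $\mathcal Tx^{-s}$ up to a relative error $\delta$, for $0\le j<N$. Then the sum over the integers of this subinterval satisfies
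\[
\sum_qe^{2\pi iF(q)}\lesssim(\mathcal TQ^{-s})^\sk Q^\sll+Q^s/\mathcal T .
\]
Exponent pairs form a convex set which contains $(\frac12,\frac12)$ and is stable under $(\sk,\sll)\mapsto(\frac{\sk}{2\sk+2},\frac{\sk+\sll+1}{2\sk+2})$, see \cite{GK}. Bourgain \cite[Theorem 6]{Bourgain} proved that $(\frac{13}{84}+\epsilon,\frac{55}{84}+\epsilon)$ is an exponent pair for all small $\epsilon>0$. We choose $C_2$ so that \eqref{close} holds with the accuracy required by the pairs we use.

\begin{lemma}\label{lemDyadic}
Let $j\in\{0,1\}$ and $V=\cO(\gamma\eta^j)$. Let $t\ge1$, $H\le4\eta_\ell$ and $Q=tH^{3/2}$, and put
\[
I_q=\int\chi_1(\eta/H)\,V\,\Gamma^{q-1}e^{i(\eta t+2\pi q\nu)}\dd\eta .
\]
There is a constant $C_3$ such that, for every exponent pair $(\sk,\sll)$ and every $0<\epsilon<1$,
\begin{align}
\sum_{q\notin[Q/C_3,C_3Q]}|I_q|&\la\gamma Ht^{-3},\label{nonstat}\\
\sum_{q\in[Q/C_3,C_3Q]}I_q&\la(\gamma t)^\epsilon H^j\,t^{-\frac56+\frac\sk3}Q^{\sll-\frac23-\frac\sk3}+\gamma^{1/3}t^{-\frac76}.\label{stat}
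\end{align}
\end{lemma}
\begin{proof}
Write $V\Gamma^{q-1}e^{2\pi iq\nu}=a_qe^{iq\Phi}$. For $\ell\ge\ell_0$ we have $a_q=V\Gamma^{-1}e^{-q\mathfrak g}$, which makes sense for real $q$. Since $\mathfrak g=\cO(\gamma)$ and $\mathfrak g\ga\gamma$, both $a_q$ and $q\partial_qa_q$ are $\cO(\gamma H^j(1+\gamma q)^{-2})$. For $\ell<\ell_0$ we have $a_q=\cO(H^je^{-cq})$.

Put $\eta=H\xi$ and $q=Qx$. The phase $\eta t+q\Phi$ becomes $tH(\xi+xH^{1/2}\Phi(H\xi))$. If $x\notin[1/C_3,C_3]$, then by \eqref{close} its $\xi$-derivative has size $tH+qH^{-1/2}$. This is $\gtrsim\max(q,t^{1/3})$. Twelve integrations by parts give \eqref{nonstat}.

Otherwise, there is one non degenerate critical point $\eta(q)\sim H$. Let $2\pi F(q)$ be the critical value. Stationary phase gives
\[
I_q=\tilde a(q)e^{2\pi iF(q)}+\text{error},\qquad\text{error}\la\gamma(1+\gamma Q)^{-2}H(tH)^{-3/2}.
\]
The amplitude $\tilde a(q)$ is $(H/t)^{1/2}a_q(\eta(q))$ times a function which is bounded in $C^1$ with respect to $x$. Note that $(H/t)^{1/2}=Q^{1/3}t^{-5/6}$. The $O(Q)$ error terms add up to
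\[
\la\gamma(1+\gamma Q)^{-2}t^{-1/2}(Q/t)^{2/3}\le\gamma^{1/3}t^{-7/6}.
\]
For $\ell<\ell_0$, the main terms can be summed trivially, thanks to the factor $e^{-cq}$.

For $\ell\ge\ell_0$, we have $2\pi F'(q)=\Phi(\eta(q))$. By \eqref{close} and the implicit function theorem, $F'(q)$ and its derivatives are relatively close to those of $b(t/\pi bq)^{1/3}$. So the definition of an exponent pair applies with $s=\frac13$ and $\mathcal T\sim t^{1/3}$. As $Q\le t$, the partial sums of $e^{2\pi iF(q)}$ are $O((t/Q)^{\sk/3}Q^\sll)$. By partial summation, the main terms add up to
\[
\la\gamma(1+\gamma Q)^{-2}H^jQ^{1/3}t^{-5/6}(t/Q)^{\sk/3}Q^\sll .
\]
We conclude with $\gamma Q(1+\gamma Q)^{-2}\le(\gamma Q)^\epsilon\le(\gamma t)^\epsilon$.
\end{proof}

The sum in \eqref{stat} is empty unless $Q\gtrsim1$, which leaves $O(\log t)$ values of $H$. For $j=1$ and the pair $(\frac12,\frac12)$, we have $Ht^{-2/3}Q^{-1/3}=t^{-4/3}Q^{1/3}\le t^{-1}$. Hence
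\begin{equation}\label{gain}
\int e^{i\eta t}\,V\sum_{q\ge1}\Gamma^{q-1}e^{2\pi iq\nu}\dd\eta\la\gamma^\epsilon t^{-1+2\epsilon}\qquad\text{if $V=\cO(\gamma\eta)$ is supported in }\eta\le2\eta_\ell ,
\end{equation}
for small $\epsilon>0$.

\begin{proof}[Proof of Theorem \ref{thmUpper}]
We use Propositions \ref{propRep} and \ref{propDec}. The regular part is $O(t^{-1+\epsilon})$. If $\sll\le\frac23+\frac\sk3$, Lemma \ref{lemDyadic} with $j=0$ bounds the contribution of $\rho_\ell$ by $\la\gamma^\epsilon t^{-\frac56+\frac\sk3+2\epsilon}$. This is summable in $\ell$, which proves the second claim.

For the first claim, take
\[
(\sk,\sll)=\tfrac35\big(\tfrac{13}{84},\tfrac{55}{84}\big)+\tfrac25\big(\tfrac{13}{194},\tfrac{152}{194}\big)=(0.11966\ldots,\,0.70625\ldots).
\]
The second point is the image of the first under the map above, so $(\sk,\sll)$ is a limit of exponent pairs. It satisfies the strict inequalities $\sll<\frac23+\frac\sk3=0.70655\ldots$ and $\frac\sk3<\frac1{25}$.
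\end{proof}

\subsection{Leading terms}
Put $\eta_q^0=(\pi bq/t)^{2/3}$ and $c_0=\frac13\sqrt{\varpi/\pi}\,e^{i\pi/4}$. Note that $\Psi_\ell=c_0V_\ell(0)$.

\begin{lemma}\label{lemOne}
Let $\mathfrak a$ be supported in $\eta\le1$, with $|(\eta\partial_\eta)^j\mathfrak a|\le B$ for $j\le4$. Then for $t,q\ge1$,
\[
\frac1{2\pi}\int_0^\infty\mathfrak a\,e^{i(\eta t+2\pi qb\eta^{-1/2})}\dd\eta=c_0\,q^{\frac13}t^{-\frac56}e^{i\varpi q^{2/3}t^{1/3}}\mathfrak a(\eta^0_q)+O(Bt^{-\frac76}).
\]
\end{lemma}
\begin{proof}
The phase has one critical point, $\eta_q^0$. The critical value is $3t\eta_q^0=\varpi q^{2/3}t^{1/3}$, and the second derivative there is $3t/(2\eta^0_q)$. On the dyadic pieces with $H\sim\eta_q^0$, stationary phase gives the main term, with error $O(BH(tH)^{-3/2})=O(Bt^{-7/6})$. On each other piece, four integrations by parts give $O(BHt^{-4/3})$.
\end{proof}

We apply the lemma to the amplitudes
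\[
\mathfrak a_{\ell,q}=V_\ell\,\Gamma^{q-1}e^{2\pi iq(\nu-b\eta^{-1/2})}.
\]
By Propositions \ref{propThr} and \ref{propDec}, they satisfy
\begin{equation}\label{freeze}
(\eta\partial_\eta)^j\mathfrak a_{\ell,q}\la\gamma q^j,\qquad\mathfrak a_{\ell,q}(\eta)-V_\ell(0)\Gamma_\ell^{q-1}\la\gamma q\,\eta^{1/8}.
\end{equation}
For fixed $\ell$, both bounds gain a factor $e^{-cq}$.

\begin{proof}[Proof of Theorem \ref{thmModes}]
We apply $\Pi_\ell$ to the representation formula. For $\ell'\ne\ell$, the operator $\Pi_\ell\Pi_{\ell'}(\sigma)$ is holomorphic and vanishes at $\sigma=\mu$. Hence $\Pi_\ell V_{\ell'}=\cO(\gamma_{\ell'}\eta)$. By \eqref{gain}, all these terms together contribute $O(t^{-1+\epsilon})$, like the regular part.

For $\ell'=\ell$, we apply Lemma \ref{lemOne} to $\Pi_\ell\mathfrak a_{\ell,q}$ and use \eqref{freeze}. Since $(\eta_q^0)^{1/8}\lesssim(q/t)^{1/12}$, the $q$-th error is $O(q^4e^{-cq}t^{-11/12})$. It remains to sum over $q$.
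\end{proof}

The formula of Theorem \ref{thmModes} is not uniform in $\ell$. We recover a uniform one by averaging in time. For large $T$, let $H_0=T^{-\frac23+\frac1{100}}$ and
\[
\phi^\flat(t)=\int H_0\,\check\chi\big(H_0(t-s)\big)\,e^{i\mu s}\tilde\phi(s)\dd s=\frac1{2\pi}\int e^{i\eta t}\chi(\eta/H_0)\,\rho(\mu-\eta)\dd\eta ,
\]
where $\check\chi$ is the inverse Fourier transform of $\chi$. The function $\tilde\phi$ is bounded and $H_0T\ge T^{1/3}$. Therefore
\begin{equation}\label{filter}
\sup_{[T,2T]}|\phi^\flat|\lesssim\sup_{[T/2,3T]}|\phi|+T^{-1}.
\end{equation}

\begin{prop}\label{propVoronoi}
Let $Z_q=\sum_\ell\Gamma_\ell^{q-1}\Psi_\ell$. Uniformly for $t\in[T,2T]$, $r\in[r_+,R]$ and $\omega\in\Sp$,
\[
t^{5/6}\phi^\flat(t)=\sum_{q\ge1}\chi(\eta_q^0/H_0)\,q^{1/3}Z_q\,e^{i\varpi q^{2/3}t^{1/3}}+O(T^{-1/25}).
\]
The $Z_q$ are uniformly bounded, and only the terms $q\le Q_0=CT^{3/200}$ occur.
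\end{prop}
\begin{proof}
We have $\Psi_\ell\la\gamma$, which bounds $Z_q$. By Proposition \ref{propDec}(1) and the argument for \eqref{filter}, the regular part contributes $O(T^{-1+\epsilon})$ to $\phi^\flat$.

If $L\ge\log T$, then $e^{CL}\gamma^{1/4}\lesssim T^{-2}$. By the $L^1$ bound on $\rho_\ell$, these values of $\ell$ are negligible on both sides, but we do not need to separate them: the estimates below are uniform in $\ell$.

For $q>Q_0$ with $C$ large, every dyadic piece meeting the support of $\chi(\eta/H_0)$ falls under \eqref{nonstat}. These terms contribute $\la\gamma T^{-3}$ to $\phi^\flat$. For $q\le Q_0$, we apply Lemma \ref{lemOne} to $\chi(\eta/H_0)\mathfrak a_{\ell,q}$ and use \eqref{freeze}. The resulting error in $t^{5/6}\phi^\flat$ is
\[
\la\gamma\big(Q_0^5T^{-1/3}+Q_0^{7/3}H_0^{1/8}\big)\lesssim\gamma T^{-1/25}.
\]
This is summable in $\ell$.
\end{proof}

\section{Failure of the $t^{-5/6}$ law}\label{secLow}
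We use two classical results. The first is Besicovitch's theorem \cite{Bes}: the cube roots of distinct cube-free positive integers are linearly independent over $\mathbb Q$.

The second is a Remez inequality. If $O\subset\Sp$ has positive measure and $g$ is a sum of spherical harmonics of degree at most $N$, then
\begin{equation}\label{remez}
\|g\|_{L^\infty(\Sp)}\le C_O^{N+1}\|g\|_{L^1(O)}.
\end{equation}
Indeed, a trigonometric polynomial of degree $N$ is bounded by $(C/\delta)^{2N}$ times its supremum on any set of measure $\delta$, see \cite{Nazarov}. The function $g$ is such a polynomial in each of the two spherical angles, and $|g|\le2\|g\|_{L^1(O)}/|O|$ on at least half of $O$. We apply the one dimensional inequality twice, using Fubini's theorem.

\begin{proof}[Proof of Theorem \ref{thmLower}]
Fix $r\ge r_+$ and $\alpha<\frac13$. Suppose that there is a set $O\subset\Sp$ of positive measure such that
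\begin{equation}\label{contra}
|\phi(t,r,\omega)|\le Ct^{-5/6}\exp\big((\log\log t)^\alpha\big)\qquad\text{for $t\ge t_0$ and }\omega\in O .
\end{equation}
We show that $\|h_\ell\|^{1/\ell}\to0$, which contradicts \eqref{hyp}.

\emph{Step 1: choice of the frequencies.} Fix $B$ with $3<B<1/\alpha$. Let $\ell$ be large and put $Q=(1-|\Gamma_\ell|)^{-1}$. By \eqref{absorb}, $Q=\gamma^{-1}e^{O(L)}$. In particular $e^{CL}=Q^{o(1)}$ as $\ell\to\infty$. We put
\[
z=(\log Q)^B,\qquad T=\exp(e^z),\qquad j=\lfloor\log Q/\log z\rfloor .
\]
Let $N\sim z/\log z$ be the number of primes in $(z/2,z]$, where $\sim$ means comparable. Let $S$ be the set of products of $j$ distinct such primes. Every $s\in S$ is squarefree and satisfies $Q^{1-o(1)}\le s\le Q$. Moreover
\[
|S|=\binom Nj\ge(N/j)^j\ge(cz^{1-1/B})^j=Q^{1-1/B-o(1)}.
\]
Therefore
\begin{equation}\label{count}
\sum_{s\in S}s^{1/3}\ge Q^{\frac43-\frac1B-o(1)},\qquad3^{|S|}\le3^Q=T^{o(1)}.
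\end{equation}

\emph{Step 2: small denominators.} Let $\xi=\sum_{s\in S}\epsilon_ss^{2/3}$ with $\epsilon_s\in\{-1,0,1\}$. The numbers $s^2$ are distinct and cube-free, so $\xi=0$ only if all $\epsilon_s$ vanish. Any $q^{2/3}$ is a positive integer multiple of the cube root of a cube-free integer. Hence $q^{2/3}+\xi=0$ only if $q\in S$, $\epsilon_q=-1$ and all other $\epsilon_s$ vanish.

In all remaining cases, we claim that $|\xi|$ and $|q^{2/3}+\xi|$ are at least $T^{-o(1)}$. For $q\ge Q^3$ this is clear, since $|\xi|\le Q^{5/3}$. Otherwise, these numbers are non zero algebraic integers of degree at most $3^{N+1}$, and their conjugates are bounded by $2Q^2$. Their norm is a non zero integer, so their modulus is at least $(2Q^2)^{-3^{N+1}}$. As $N=o(z)$ and $\log T=e^z$, this is $T^{-o(1)}$.

\emph{Step 3: the Riesz product.} Fix $\omega\in O$ and define
\[
K(t)=\prod_{s\in S}\Big(1+\cos\big(\varpi s^{2/3}t^{1/3}+\arg Z_s(r,\omega)\big)\Big)\ge0 .
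\]
It is a sum of $3^{|S|}$ exponentials $e^{i\varpi\xi t^{1/3}}$, with coefficients of modulus at most $1$. Denote by $\langle\cdot\rangle$ the average over $[T,2T]$. If $g$ is bounded and has total variation $O(1)$, then $\langle g\,e^{i\varpi\xi t^{1/3}}\rangle=O(|\xi|^{-1}T^{-1/3})$. Step 2 and \eqref{count} give $\langle K\rangle=1+o(1)$.

We multiply the formula of Proposition \ref{propVoronoi} by $K$ and average. For $q\in S$ the cutoff is equal to $1$, because $Q=T^{o(1)}$. The oscillating terms contribute $O(Q_0^{4/3}T^{-1/3+o(1)})=o(1)$. Thus
\[
\langle K\,t^{5/6}\phi^\flat\rangle=\frac12\sum_{s\in S}s^{1/3}|Z_s(r,\omega)|+o(1).
\]
By \eqref{filter} and \eqref{contra}, the left side is $O(\exp(2z^\alpha))$. This is $Q^{o(1)}$, since $\alpha B<1$. All the estimates are uniform in $\omega\in O$, so
\begin{equation}\label{sumZ}
\sum_{s\in S}s^{1/3}\|Z_s(r,\cdot)\|_{L^1(O)}\le Q^{o(1)}.
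\end{equation}

\emph{Step 4: isolating one multipole.} The part of $Z_s$ of degree larger than $2\ell$ is $\la\gamma_\ell^2$. Applying \eqref{remez} to the remaining part, we get
\[
\|\Pi_\ell Z_s\|_{L^2}\la\|Z_s\|_{L^1(O)}+\gamma_\ell^2 .
\]
On the other hand, $\Pi_\ell Z_s=\Gamma_\ell^{s-1}\Psi_\ell$, and $|\Gamma_\ell|^s\ge\frac14$ for $s\le Q$. We also have $|e^{i\mu r_*}u_\ell(r)|\ga1$. At $r=r_+$ this modulus is $1$. For $r>r_+$ the bound follows from $|u_\ell||Du_\ell|\ge\varsigma$ and Lemma \ref{lemBarrier}(1). Hence $\|\Pi_\ell Z_s\|_{L^2}\ga\gamma\|h_\ell\|$.

We multiply by $s^{1/3}$, sum over $S$, and use \eqref{count}, \eqref{sumZ} and $\gamma=Q^{-1+o(1)}$. This gives
\[
Q^{\frac13-\frac1B-o(1)}\|h_\ell\|\le Q^{o(1)}.
\]
Since $B>3$ and $Q=L^{4L}e^{O(L)}$, we conclude that $\|h_\ell\|\le L^{-cL}$ for large $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmDich}]
Let $K_0$ be the compact set in the statement and put $F=\Sigma(\phi_1-i\mu\phi_0)$. Take $R$ so large that $K_0\subset\{r<R-1\}$. Assume that \eqref{hyp} fails, so that $\|h_\ell\|$ decays faster than any exponential. At $\sigma=\mu$, we define on $\{r_+<r<R\}$
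\[
\psi=\sum_\ell\int G_Y(r,r')\,\Pi_\ell F(r')\dd r',\qquad\psi'=\sum_\ell\frac{u_Y(r)}{W(u_Y,u_\ell)}\,h_\ell .
\]
The first series converges by Proposition \ref{propPoly}(c), and $\hat P(\mu)\psi=F$. By Lemma \ref{lemBarrier}(1) and (3), $u_Y(r)/W(u_Y,u_\ell)\la1$ locally uniformly in $r$. So the second series converges as well, and $\hat P(\mu)\psi'=0$. By \eqref{moments}, $\psi=\psi'$ for $r>R-1$.

The operator $\hat P(\mu)$ is elliptic with analytic coefficients, and the complement of $K_0$ in $\{r_+<r<R\}$ is connected. Hence $\psi=\psi'$ on this complement, and in particular near the horizon. There, $\Pi_\ell\psi$ is proportional to $u_\ell(r)$, while $\Pi_\ell\psi'$ is proportional to $u_Y(r)h_\ell$. These two radial solutions are independent, so $h_\ell=0$ for all $\ell$.

If all the $h_\ell$ vanish, the holomorphic factor $\int u_+\Pi_\ell(\sigma)\hat f\dd r'$ in $V_\ell$ vanishes at $\sigma=\mu$. Thus $V_\ell=\cO(\gamma\eta)$. Propositions \ref{propRep} and \ref{propDec}, together with \eqref{gain}, then give $\phi=O(\ft^{-1+\epsilon})$.
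\end{proof}

\end{document}
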